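\documentclass[10pt]{amsart}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}{Conjecture}

\begin{document}

\title{Cherry flows have measure zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We rotate a $C^1$ vector field with nondegenerate zeros on a closed orientable surface by a constant angle, and prove that for Lebesgue almost every angle the resulting flow is Morse--Smale or transitive. Thus Cherry flows, in any genus, with any number of saddles and with arbitrary eigenvalues, occur only for a null set of angles, and so do Denjoy flows. If the field has a sink or a source, almost every rotation of it is Morse--Smale. For such fields we obtain a measure-theoretic version of Peixoto's theorem, and the finiteness of physical measures in typical families predicted by Palis. The proof uses no distortion estimates. It combines the integrability of the return time, for almost every angle, with the construction of a bounded holomorphic function on the disk which tends to zero at the exceptional angles.
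\end{abstract}
\maketitle

\section{Introduction and results}

The statistical behavior of a dynamical system can be very complicated, but one expects it to be simple for most systems. Palis \cite{Pa} conjectured, among other things, that in a generic family with finitely many parameters, almost every parameter has finitely many physical measures, whose basins cover almost every point. The word \emph{most} is meant here in the sense of Lebesgue measure, and this asks for much more than an open and dense set.

Flows on orientable surfaces show the difference well. Peixoto \cite{Pe} proved that Morse--Smale flows are open and dense. Nevertheless, by the work of Arnold and Herman \cite{He}, quasi-periodic flows on the torus fill a set of parameters of positive measure, and translation flows in higher genus are transitive in all but countably many directions \cite{Ke}. The other source of nontrivial recurrence is provided by the Cherry flows, in which the closure of a recurrent orbit is nowhere dense and the remaining orbits meet the basins of sinks or sources. Saghin and Vargas \cite{SV}, and then Palmisano \cite{Pl} and Yang \cite{Y}, described the invariant and physical measures of Cherry flows with one saddle. The answer depends on the divergence at the saddle. The stated motivation of \cite{SV} is the ergodic theory of general flows on surfaces, where one meets Cherry flows with many saddles and in higher genus (see \cite{MP} for recent constructions). We ask here how often all these flows occur.

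The closest earlier results are those of Boyd \cite{Bo}, Veerman \cite{V} and \'Swi\c{a}tek \cite{Sw}. For monotone families of circle maps with one flat interval, under assumptions on the smoothness and on the behavior at the ends of the interval, they show that the rotation number is rational almost everywhere. There are results of the same type for piecewise contractions \cite{NPR}. These proofs rely on expansion, contraction or control of distortion. No such tool is available when saddles of positive and of negative divergence are both present, or when the flow is only $C^1$.

Throughout the paper $M$ is a closed connected oriented surface of genus $g$ with a smooth Riemannian metric, $J$ is the rotation by $\pi/2$ in $TM$, and $X$ is a $C^1$ vector field whose zeros, if any, are nondegenerate ($\det DX\neq0$). We consider the rotated fields of Duff \cite{D},
$$
X_\theta=\cos\theta\, X+\sin\theta\, JX,\qquad \theta\in\R/2\pi\Z .
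$$
We call a point, or its orbit, {\it recurrent} if it belongs to its own $\omega$-limit set and is neither fixed nor periodic. A flow is {\it transitive} if it has a dense recurrent orbit. It is {\it Morse--Smale} if it has finitely many zeros and closed orbits, all hyperbolic, every $\alpha$- and $\omega$-limit set is one of them, and there are no saddle connections. An invariant probability measure is {\it physical} if it is the limit of the time averages along a set of orbits of positive area, called its basin. A Morse--Smale flow has finitely many physical measures, carried by the sinks and the attracting closed orbits, and their basins cover almost all of $M$.

Our main result excludes Cherry flows, and also Denjoy flows, for almost every angle. Nothing is assumed about the number of saddles or about their eigenvalues.

\begin{thm}\label{dense}
(Recurrent orbits are dense) For Lebesgue almost every $\theta$, every recurrent orbit of $X_\theta$ is dense in $M$.
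\end{thm}

From this we get a version of Peixoto's theorem for Lebesgue measure.

\begin{thm}\label{peixoto}
(Almost every rotation) For Lebesgue almost every $\theta$, the flow of $X_\theta$ is Morse--Smale or transitive. If $X$ has a zero of index $+1$, for instance a sink or a source, then $X_\theta$ is Morse--Smale for almost every $\theta$.
\end{thm}

On the torus a field with a nondegenerate zero always has one of index $+1$, and a transitive flow without zeros is uniquely ergodic. So on the torus, for every $X$ and almost every $\theta$, the flow of $X_\theta$ has finitely many physical measures, whose basins cover almost every point.

Rotated families are special, but they give information on all families. Let $1\leq r\leq\infty$ and $k\geq1$, and give the space of families $(X^p)_{p\in[0,1]^k}$ of vector fields on $M$ the $C^r$ topology in the parameter and the point jointly.

\begin{thm}\label{families}
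(Typical families) There is a residual set of $C^r$ families with the following property. For Lebesgue almost every $p$ such that $X^p$ has a nondegenerate zero of index $+1$, the field $X^p$ is Morse--Smale.
\end{thm}

One case is left open by these results: $g\geq2$ and all the zeros are saddles. The transitive alternative in Theorem \ref{peixoto} cannot be removed there, because of translation flows. We expect it to be exceptional, but we do not prove this.

\begin{conj}\label{conjecture}
If some saddle of $X$ has nonzero divergence, then $X_\theta$ is Morse--Smale for almost every $\theta$.
\end{conj}

The proof of Theorem \ref{dense} goes as follows. Fix a small disk $B\subset M$. We deform the complex structure of $M$ holomorphically in a parameter $\la\in\D$, leaving it unchanged on $B$, so that the orbits of $X_\theta$ outside $B$ are shrunk as $\la\to e^{2i\theta}$. The restrictions to $B$ of the holomorphic one-forms give a bounded holomorphic function of $\la$. A recurrent orbit which avoids $B$ forces this function to tend to zero, and this can happen only at a null set of boundary points.

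The idea of turning a monotone family into a holomorphic family of Riemann surfaces goes back to Arnold's complex rotation numbers (see \cite{BG}). Forni \cite{F} used the Cauchy--Riemann operators and boundary values of holomorphic functions to study almost every direction on a translation surface, and the use of nonvanishing boundary values is familiar from the spectral theory of Szeg\H{o} and Kotani. The ingredients added here are the fixed disk $B$ and an energy estimate which holds for an arbitrary, possibly singular, invariant measure.

In Section 2 we study close returns and construct invariant measures. Section 3 contains the energy estimate and Section 4 the proof of Theorem \ref{dense}. In the last section we deduce Theorems \ref{peixoto} and \ref{families} and mention some questions.

\section{Close returns and invariant measures}

There are no recurrent orbits on the sphere, so in Sections 2--4 we assume $g\geq1$. Let $M^*$ be $M$ minus the zeros of $X$, let $Y_\theta=JX_\theta$, and let $\phi_t$ and $\psi_s$ be the flows of $X_\theta$ and $Y_\theta$; we omit $\theta$ from their notation. On $M^*$ we use the measure $dm=dA/|X|^2$, where $dA$ is the area. The letter $C$ stands for positive constants which may change from line to line.

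We first note that flow boxes have a uniform shape, even near the zeros.

\begin{lem}\label{boxes}
There exist $\tau\in(0,1)$ and $C$ such that, for all $\theta$ and all $x\in M^*$:
\begin{enumerate}
\item the maps $(t,s)\mapsto\psi_s\phi_tx$ and $(t,s)\mapsto\phi_t\psi_sx$ are embeddings of $[-\tau,\tau]^2$, whose Jacobians with respect to $m$ lie between $1/C$ and $C$;
\item $|D\psi_s(X_\theta(x))-X_\theta(\psi_sx)|\leq C|s|\,|X(\psi_sx)|$ for $|s|\leq\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
We work in a chart of a fixed finite atlas. The fields $X_\theta$ and $Y_\theta$ are uniformly Lipschitz and have norm $|X|$. By Gronwall's inequality the points $\psi_s\phi_tx$ and $\phi_t\psi_sx$ lie within $C(|t|+|s|)|X(x)|$ of $x$. Hence the two fields at these points differ from their values at $x$ by at most $C(|t|+|s|)|X(x)|$. Also $D\phi_t$ and $D\psi_s$ differ from the identity by at most $C|t|$ and $C|s|$. This gives (2). It also shows that the partial derivatives of the maps in (1) differ from the orthogonal vectors $X_\theta(x)$, $Y_\theta(x)$ by at most $C\tau|X(x)|$, which gives (1) when $\tau$ is small.
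\end{proof}

A {\it return} of $X_\theta$ is a triple $(x,T,s)$ where $x$ is recurrent, $T>0$, $0<|s|\leq\tau$ and $\phi_Tx=\psi_sx$. By Lemma \ref{boxes} we have $T>\tau$. The {\it loop} of the return follows the orbit from $x$ to $\phi_Tx$ and comes back to $x$ along the orbit of $Y_\theta$. The {\it class} of the return is the class of its loop in $H_1(M;\Z)$. The next lemma says that the class of a close return almost determines the angle.

\begin{lem}\label{angle}
Let $(x,T,s)$ and $(x',T',s')$ be returns of $X_\theta$ and $X_{\theta'}$ with the same class, with $ss'>0$ and $|s|,|s'|\leq\e$. Then $|\sin(\theta'-\theta)|\leq C\e$, where $C$ depends only on $X$ and the metric.
\end{lem}

\begin{proof}
We take $s,s'>0$; the other case is symmetric. Let $\gamma$ be the loop of the first return and let $\phi',\psi'$ be the flows for the angle $\theta'$. With $b(t)=\max(0,1-t/\tau)$, the curve
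$$
\gamma'(t)=\psi'_{s'b(t)}\phi'_tx',\qquad 0\leq t\leq T',
$$
is closed, piecewise $C^1$ and homotopic to the loop of the second return. By Lemma \ref{boxes} its velocity is $X_{\theta'}+O(\e|X|)$. Suppose that the conclusion fails for a large $C$. After exchanging the two returns if necessary, $\sin(\theta'-\theta)>C\e$. Then $\det(X_\theta,\dot\gamma')>0$ all along $\gamma'$, so the orbits of $X_\theta$ cross $\gamma'$ only with positive sign.

After time $T$, the orbit of $x$ can meet $\gamma$ only on the open arc $I=\{\psi_ux:0<u<s\}$. It crosses $\gamma$ there with negative sign, because $\gamma$ runs along $I$ with velocity $-Y_\theta$. We claim that it does so at arbitrarily large times. By recurrence, the orbit passes at arbitrarily large times through points $\psi_ux$ with $u\neq0$ arbitrarily small. If $u>0$, such a point is in $I$. If $u<0$, we follow it for a time close to $T$. As $M$ is oriented, the holonomy along the orbit preserves the direction of $Y_\theta$, so we arrive at a point $\psi_{s+u'}x$ with $u'<0$ small, which is in $I$.

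Choose $t_0>T$ such that $\phi_{t_0}x$ is not on $\gamma\cup\gamma'$, and a disk around this point disjoint from $\gamma\cup\gamma'$. Follow the orbit from time $t_0$ until it has crossed $I$ and is back in the disk, and close it up inside the disk. The closed curve $\Gamma$ so obtained has intersection numbers $\Gamma\cdot\gamma<0\leq\Gamma\cdot\gamma'$. This is impossible, since $\gamma$ and $\gamma'$ are homologous.
\end{proof}

An orbit may spend a long time near the zeros, so we use a clock which stops there. Let $V$ be a union of disjoint closed disks around the zeros. Let $\chi:M\to[0,1]$ be continuous, with compact support in $M^*$ and equal to $1$ outside $V$. Put
$$
L(x,T)=\int_0^T\chi(\phi_tx)\,dt,\qquad \kappa=\frac1{2g+2}.
$$

\begin{lem}\label{diophantine}
There is a set $\Theta$ of full measure such that, for $\theta\in\Theta$, all the zeros of $X_\theta$ are hyperbolic and there exist $c>0$ and $\e_0\in(0,\tau)$, depending on $\theta$, such that every return of $X_\theta$ with $|s|\leq\e_0$ satisfies $L(x,T)\geq c|s|^{-\kappa}$.
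\end{lem}

\begin{proof}
If $P$ is the linear part of $X$ at a zero, the linear part of $X_\theta$ has the same determinant, and its trace is $\cos\theta\tr P+\sin\theta\tr(JP)$. If $\det P<0$ the zero is always a hyperbolic saddle. If $\det P>0$, then $\tr P$ and $\tr(JP)$ are not both zero, because a symmetric traceless matrix has nonpositive determinant. So the zero is a hyperbolic sink or source except for two values of $\theta$.

Choose smooth closed forms $\beta_1,\dots,\beta_{2g}$ which vanish on $V$ and represent a basis of $H^1(M;\Z)$, and put $\|h\|=\max_j|\int_h\beta_j|$. The class $h$ of a return satisfies $\|h\|\leq C(L(x,T)+1)$. There are $(2n+1)^{2g}$ classes with $\|h\|\leq n$. By Lemma \ref{angle}, the set of angles having a return with $\|h\|\leq n$ and $|s|\leq n^{-2g-2}$ has outer measure at most $Cn^{-2}$. By the Borel--Cantelli lemma, almost every $\theta$ belongs to only finitely many of these sets. For such $\theta$ and small $|s|$, taking $n=\lfloor|s|^{-\kappa}\rfloor$ gives $\|h\|>n$, and the estimate follows.
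\end{proof}

For a particular Cherry flow the return time may fail to be integrable, and then the only invariant probability measures sit at the zeros \cite{SV}. For angles in $\Theta$ this does not happen.

\begin{prop}\label{measure}
Let $\theta\in\Theta$, let $x$ be recurrent for $X_\theta$, and let $\Lambda$ be the closure of its orbit. There is a finite invariant measure $\nu$ on $\Lambda\cap M^*$ which gives zero mass to every orbit, and there is a smooth closed one-form $\beta$ such that $\int\beta(X_\theta)\,d\nu>0$.
\end{prop}

\begin{proof}
In this proof the constants depend on $\theta$. Write $L(T)=L(x,T)$. The point $x$ has returns with arbitrarily small $|s|$, so $L(T)\to\infty$ by Lemma \ref{diophantine}. Consider on $M^*$ the measures
$$
\nu_T=\frac1{L(T)}\int_0^T\delta_{\phi_tx}\,dt .
$$
For $y\in M^*$ and $0<\e\leq\e_0/2$, let $P_y(\e)=\{\phi_t\psi_sy:|t|<\tau,\ |s|<\e\}$. Two passages of the orbit of $x$ through the arc $\{\psi_sy:|s|<\e\}$ form a return with $|s|<2\e$. Hence there are at most $1+C\e^\kappa(L(T)+2\tau)$ passages in the time interval $[-\tau,T+\tau]$, and
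$$
\limsup_{T\to\infty}\nu_T(P_y(\e))\leq C\e^\kappa .
$$
So the measures $\nu_T$ are locally bounded on $M^*$. Let $\nu$ be a vague limit along a sequence $T\to\infty$. It is invariant, it is carried by $\Lambda$, it satisfies $\int\chi\,d\nu=1$, and
\begin{equation}\label{holder}
\nu(P_y(\e))\leq C\e^\kappa\qquad(y\in M^*,\ 0<\e\leq\e_0/2).
\end{equation}
Letting $\e\to0$ we see that every orbit has zero mass.

Next we show that $\nu$ is finite. The set $\Lambda$ contains no sink and no source, so it is enough to look near a saddle. Choose points $y_1,y_2$ on its two local stable separatrices. Near the saddle, the distance to the local stable manifold grows exponentially along orbits. Therefore every point of a small neighborhood $W$ of the saddle, outside the local invariant manifolds, has the form $\phi_t\psi_sy_i$ with $s\neq0$ small and $0\leq t\leq C\log(1/|s|)$. The points with $e^{-j-1}\leq|s|<e^{-j}$ are covered by at most $Cj$ images under the flow of the sets $P_{y_i}(e^{-j})$. The separatrices have zero mass, so by invariance and \eqref{holder},
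$$
\nu(W\cap M^*)\leq C\sum_jje^{-\kappa j}<\infty .
$$

The set $\Lambda$ contains no closed orbit. Otherwise the orbit of $x$ would have returns with bounded $T$ and arbitrarily small $|s|$, against Lemma \ref{diophantine}. By the Poincar\'e recurrence theorem, the support of $\nu$ then contains a recurrent point. It is classical that every recurrent orbit meets a smooth simple closed curve transverse to the flow \cite[Chapter 4]{PM}. On a thin collar of this curve take a transverse coordinate $u$ with $du(X_\theta)>0$. Then $\beta=b(u)\,du$ has the required property, where $b\geq0$ is a bump function which is positive on the curve.
\end{proof}

\section{The energy estimate}

Fix $\theta\in\Theta$ and let $\Lambda$ and $\nu$ be as in Proposition \ref{measure}. For a smooth closed complex one-form $w$ put
$$
A(w)=\int w(X_\theta)\,d\nu .
$$
Since $\nu$ is finite and invariant, $\int dh(X_\theta)\,d\nu=0$ for every $C^1$ function $h$ on $M$. So $A(w)$ depends only on the cohomology class of $w$; this is the asymptotic cycle of Schwartzman \cite{Sc}. It is real on real classes, and it is not zero by Proposition \ref{measure}. We extend it, through cohomology, to closed forms with $L^2$ coefficients.

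Let $B$ be a closed disk disjoint from $\Lambda$. Put $e=X_\theta/|X|$ on $M^*$, and for $0<\e<1$ define
$$
E_\e(w)=\int_{M\setminus B}\Big(\frac1\e|w(e)|^2+\e|w(Je)|^2\Big)dA .
$$
This is the Dirichlet energy outside $B$ after the orbits have been shrunk by the factor $\e$.

\begin{prop}\label{energy}
There is a function $\delta(\e)$, tending to $0$ as $\e\to0$, such that for small $\e$ and every closed $L^2$ form $w$,
$$
|A(w)|\leq\delta(\e)\,E_\e(w)^{1/2}.
$$
\end{prop}

\begin{proof}
The idea is to spread $\nu$ over a distance $\e$ across the flow. This does not change the asymptotic cycle, and it tilts the orbits only by an angle of order $\e$.

A closed $L^2$ form is an $L^2$ limit of smooth closed forms in the same class, so we may assume that $w$ is smooth. The form $\psi_s^*w-w$ is the differential of the $C^1$ function $\int_0^sw(Y_\theta)\circ\psi_u\,du$. Using this and the invariance of $\nu$, we get for all $s$ and $t$
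$$
A(w)=\int w\big(D\psi_s(X_\theta(\phi_ty))\big)\,d\nu(y).
$$
Let $G=|w(X_\theta)|+\e|w(Y_\theta)|$. For $0\leq s\leq\e\leq\tau$, Lemma \ref{boxes}(2) bounds the integrand by $C\,G(\psi_s\phi_ty)$. Put
$$
Q_y=\{\psi_s\phi_ty:0\leq t\leq\tau,\ 0\leq s\leq\e\},\qquad \rho(z)=\nu\{y:z\in Q_y\}.
$$
Averaging over $t\in[0,\tau]$ and $s\in[0,\e]$, and using Lemma \ref{boxes}(1), we obtain
$$
|A(w)|\leq\frac C\e\int\!\!\int_{Q_y}G\,dm\,d\nu(y)=\frac C\e\int G\rho\,dm .
$$
For $y\in\Lambda$ the set $Q_y$ lies within distance $C\e$ of $\Lambda$, so $\rho$ vanishes on $B$ when $\e$ is small. By the Cauchy--Schwarz inequality,
$$
|A(w)|\leq C\Big(\frac1\e\int_{M\setminus B}G^2dm\Big)^{1/2}\Big(\frac1\e\int\rho^2dm\Big)^{1/2}.
$$
The first bracket is at most $2E_\e(w)$. For the second, let $N_\e$ be the set of pairs $(y,y')$ such that $Q_y$ meets $Q_{y'}$. Since $m(Q_y)\leq C\e$,
$$
\frac1\e\int\rho^2dm=\frac1\e\iint m(Q_y\cap Q_{y'})\,d\nu(y)\,d\nu(y')\leq C\,(\nu\times\nu)(N_\e).
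$$
As $\e$ decreases to $0$, the sets $N_\e$ decrease to a set of pairs which lie on a common orbit. This set is null for $\nu\times\nu$, because orbits have zero mass. As $\nu$ is finite, we can take $\delta(\e)=C(\nu\times\nu)(N_\e)^{1/2}$.
\end{proof}

\section{Recurrent orbits are dense}

In this section we fix a closed disk $B\subset M$ and construct a holomorphic function which depends on $X$ and $B$, but not on $\theta$.

We regard $M$ as a Riemann surface with complex structure $J$. Let $L^{1,0}$ and $L^{0,1}$ be the spaces of $L^2$ forms of types $(1,0)$ and $(0,1)$. The squared norm of $f\,dz$ and of $f\,d\bar z$ is $\int|f|^2dx\,dy$. Let $\Omega$ be the $g$-dimensional space of holomorphic one-forms. The Hodge decomposition gives orthogonal sums
$$
L^{1,0}=\Omega\oplus\partial W^{1,2},\qquad L^{0,1}=\overline\Omega\oplus\bar\partial W^{1,2},
$$
where $W^{1,2}$ is the Sobolev space of complex functions on $M$, and Stokes' formula gives $\|\partial u\|=\|\bar\partial u\|$. Hence the operator
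$$
S:L^{0,1}\to L^{1,0},\qquad S(\overline{\alpha'}+\bar\partial u)=\partial u\quad(\alpha'\in\Omega),
$$
has norm at most $1$. In a holomorphic coordinate write $\xi=dz(X)$, and define $\sigma:L^{1,0}\to L^{0,1}$ by
$$
\sigma(f\,dz)=-\frac\xi{\bar\xi}\,f\,d\bar z\quad\text{on }M^*\setminus B,\qquad\sigma(f\,dz)=0\quad\text{on }B .
$$
This does not depend on the coordinate, and $\|\sigma\|\leq1$. For $\la\in\D$ and $\alpha\in\Omega$ we put, as in the usual solution of the Beltrami equation,
$$
a=a_\la(\alpha)=(1-\la S\sigma)^{-1}\alpha,\qquad w=w_\la(\alpha)=a+\la\sigma a .
$$
Both are linear in $\alpha$ and holomorphic in $\la$. Define
\begin{equation}\label{Q}
q(w)=\frac i2\int_Mw\wedge\overline w=\int_M\re w\wedge\im w=\|a\|^2_{B}+(1-|\la|^2)\|a\|^2_{M\setminus B},
\end{equation}
where the subscripts indicate the domain of integration.

\begin{lem}\label{forms}
Let $\la\in\D$.
\begin{enumerate}
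\item The form $w$ is closed and $\|a\|_B^2\leq q(w)\leq\|\alpha\|^2$.
\item For every real harmonic form $\eta$ there is $\alpha\in\Omega$ such that $\re w$ is cohomologous to $\eta$, and $\|\eta\|_{L^2}\leq2\|\alpha\|$.
\item If $\la=te^{2i\theta}$ with $0<t<1$ and $\e=(1-t)/(1+t)$, then $E_\e(w)\leq2q(w)$, where $E_\e$ is defined with the angle $\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\la\sigma a=\overline{\alpha'}+\bar\partial u$ with $\alpha'\in\Omega$. Then $a=\alpha+\partial u$, so
$$
w=\alpha+\overline{\alpha'}+du
$$
is closed, and
$$
q(w)=\|a\|^2-\|\la\sigma a\|^2=\|\alpha\|^2-\|\alpha'\|^2 .
$$
Together with \eqref{Q} this proves (1). It also gives $\|\alpha'\|\leq\|\alpha\|$.

If $\re w$ is exact then $q(w)=0$, so $a=0$ by \eqref{Q}, and $\alpha=0$. Thus the real-linear map $\alpha\mapsto[\re w]$ from $\Omega$ to $H^1(M;\R)$ is injective. Both spaces have real dimension $2g$, so it is onto. The harmonic representative of $[\re w]$ is $\re(\alpha+\alpha')$, whose norm is at most $2\|\alpha\|$. This proves (2).

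At a point of $M^*\setminus B$ choose the coordinate $z=x+iy$ so that $\partial_x=e$ and $\partial_y=Je$ at that point. Then $\xi=|X|e^{-i\theta}$ there. If $a=f\,dz$, we get $w=f(dz-t\,d\bar z)$, so $w(e)=(1-t)f$ and $w(Je)=i(1+t)f$. Therefore
$$
\frac1\e|w(e)|^2+\e|w(Je)|^2=2(1-t^2)|f|^2,
$$
and (3) follows from \eqref{Q}.
\end{proof}

Let $R_\la$ be the linear map from $\Omega$ to the $L^2$ forms on $B$ given by $R_\la\alpha=a_\la(\alpha)|_B$, and let
$$
\Delta_B(\la)=\det(R_0^*R_\la).
$$
This function is holomorphic on $\D$. By Lemma \ref{forms}(1) we have $\|R_\la\|\leq1$. The modulus of $\Delta_B(\la)$ is at most the product of the singular values of $R_\la$, hence at most the smallest of them, and so
\begin{equation}\label{det}
|\Delta_B(\la)|\leq\frac{q(w_\la(\alpha))^{1/2}}{\|\alpha\|}\leq1\qquad\text{for every }\alpha\in\Omega\setminus\{0\}.
\end{equation}
The map $R_0$ is the restriction of holomorphic forms to $B$. It is injective, so $\Delta_B(0)>0$.

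\begin{proof}[Proof of Theorem \ref{dense}]
Suppose that $\theta\in\Theta$ and that $X_\theta$ has a recurrent orbit whose closure is disjoint from $B$. We will show that
\begin{equation}\label{zero}
\lim_{t\to1}\Delta_B(te^{2i\theta})=0 .
\end{equation}
Let $A\neq0$ be the asymptotic cycle from Section 3. By Poincar\'e duality there is a real harmonic form $\eta\neq0$ such that $A(w)=\int\eta\wedge w$ for all closed forms $w$. For $\la=te^{2i\theta}$ and $\e=(1-t)/(1+t)$, choose $\alpha$ as in Lemma \ref{forms}(2) and put $w=w_\la(\alpha)$. By Proposition \ref{energy} and Lemma \ref{forms}(3), for $t$ close to $1$,
$$
q(w)=\int\re w\wedge\im w=\int\eta\wedge\im w=\im A(w)\leq\delta(\e)\,(2q(w))^{1/2}.
$$
Thus $q(w)^{1/2}\leq\sqrt2\,\delta(\e)$, while $\|\alpha\|\geq\|\eta\|_{L^2}/2$. By \eqref{det},
$$
|\Delta_B(te^{2i\theta})|\leq\frac{2\sqrt2\,\delta(\e)}{\|\eta\|_{L^2}},
$$
which proves \eqref{zero}.

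A bounded holomorphic function on $\D$ which is not identically zero has a nonzero radial limit at almost every point of the circle \cite[Theorem 17.18]{R}. So \eqref{zero} holds only for a null set of angles. Now let $B$ run through a countable family of closed disks whose interiors form a base of the topology of $M$. The closure of an orbit which is not dense misses one of them. Outside the union of the corresponding null sets and the complement of $\Theta$, every recurrent orbit is therefore dense.
\end{proof}

\section{Typical flows}

We use two classical facts about $C^1$ vector fields on $M$ (see \cite{Pe} and \cite[Chapter 4]{PM}). First, Morse--Smale fields form an open set. Second, a field is Morse--Smale if its zeros and closed orbits are hyperbolic, it has no saddle connections, and neither the field nor its opposite has a recurrent orbit. The next lemma is a standard property of rotated fields, in the spirit of \cite{D}; we recall the proof.

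\begin{lem}\label{KS}
For almost every $\theta$, the zeros and the closed orbits of $X_\theta$ are hyperbolic and there are no saddle connections.
\end{lem}

\begin{proof}
The zeros were treated in the proof of Lemma \ref{diophantine}. Near a closed orbit of $X_{\theta_0}$ of period $T$, the return map $P(u,\theta)$ to a transversal is $C^1$. Since $\partial_\theta X_\theta=JX_\theta$, the variational equation shows that $\partial_\theta P$ at the closed orbit is a nonzero multiple of
$$
\int_0^T|X(\phi_tx)|^2\exp\Big(\int_t^T\operatorname{div}X_{\theta_0}(\phi_sx)\,ds\Big)dt>0 .
$$
So the solutions of $P(u,\theta)=u$ form locally a $C^1$ graph $\theta=\vartheta(u)$, and the nonhyperbolic ones are the critical points of $\vartheta$. The critical values of a $C^1$ function of one variable form a null set, and countably many such graphs account for all the closed orbits of all the fields $X_\theta$.

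Let $\Gamma$ be a saddle connection of $X_{\theta_0}$ and let $\theta$ be slightly larger than $\theta_0$. The eigendirections at the saddles turn in the positive sense as $\theta$ increases. So the unstable separatrix of $X_\theta$ which continues $\Gamma$ starts on the left of $\Gamma$, and the stable one arrives from the right. But $X_\theta$ crosses $\Gamma$ only from right to left. Hence $X_\theta$ has no connection which follows $\Gamma$ closely. The same holds for $\theta$ slightly smaller than $\theta_0$. The local invariant manifolds depend continuously on $\theta$, so by compactness, for each $n$, only finitely many angles have a connection which goes from a fixed local unstable manifold to a fixed local stable manifold in time at most $n$. Thus only countably many angles have connections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{peixoto}]
Take $\theta$ as in Lemma \ref{KS}, and such that the conclusion of Theorem \ref{dense} holds for $X_\theta$ and for $X_{\theta+\pi}=-X_\theta$. If neither field has a recurrent orbit, then $X_\theta$ is Morse--Smale. Otherwise one of them has a dense recurrent orbit. In that case the orbits of any two nonempty open sets meet, at arbitrarily large positive and negative times, so by Baire's theorem $X_\theta$ is transitive.

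If $X$ has a zero of index $+1$, this zero is a hyperbolic sink or source of $X_\theta$. The closure of a recurrent orbit cannot contain it, so the second alternative is excluded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{families}]
Let $\mathcal U$ be the open set of vector fields having a nondegenerate zero of index $+1$. For a closed cube $K\subset[0,1]^k$ with rational vertices, let $\mathcal F_K$ be the open set of families with $X^p\in\mathcal U$ for all $p\in K$. Let $\mathcal G_{K,n}\subset\mathcal F_K$ consist of the families for which
$$
\operatorname{Leb}\{p\in K:\ X^p\text{ is not Morse--Smale}\}<1/n .
$$
This set is open, because a compact set of Morse--Smale parameters remains Morse--Smale for all nearby families.

It is also dense in $\mathcal F_K$. Indeed, any family in $\mathcal F_K$ can be approximated by a $C^\infty$ family in $\mathcal F_K$ which is transverse to the zero section. By Sard's theorem, the zeros of $X^p$ are then nondegenerate for almost every $p$. By Theorem \ref{peixoto} and Fubini's theorem, for almost every $\theta$ the rotated field $(X^p)_\theta$ is Morse--Smale for almost every $p\in K$. Such a $\theta$ can be taken arbitrarily small.

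The union of $\mathcal G_{K,n}$ with the complement of the closure of $\mathcal F_K$ is therefore open and dense. Take a family in the intersection of these unions over all $K$ and $n$. The set of $p$ with $X^p\in\mathcal U$ is a countable union of cubes $K$ for which the family lies in $\mathcal F_K$, and almost every parameter of each such cube is Morse--Smale.
\end{proof}

The disk $B$ is used in an essential way, since it is what keeps the holomorphic forms from degenerating. A transitive flow leaves no room for it, and Conjecture \ref{conjecture} needs a substitute coming from the eigenvalues of the saddles. It would also be interesting to know how small the exceptional set in Theorem \ref{dense} is. The argument gives measure zero and no bound on the Hausdorff dimension. Finally, rotations do not exist on nonorientable surfaces, and our method says nothing about the $C^r$ density of Morse--Smale flows there (see \cite{GP}).

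\end{document}
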